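\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{enumerate}
\usepackage{times}

\DeclareMathOperator{\Cay}{Cay}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmm}{Theorem}
\newtheorem{corr}[thmm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remm}[thmm]{Remark}
\newtheorem{rem}[thm]{Remark}

\title{The least rank of a non-free subgroup of a random group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gromov asked in 2003 about the existence and nonexistence of non-free subgroups in random groups. We determine how many generators such a subgroup needs in the density model, with relators of length $\ell$.

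At every density $0<d<1/2$, a random group contains a non-free subgroup of infinite index with $O(\log\ell/\log\log\ell)$ generators. At almost every density this is optimal: every subgroup generated by at most $c\log\ell/\log\log\ell$ elements, of arbitrary lengths, is free or has index at most two.
\end{abstract}
\tableofcontents

\section{Introduction}

Magnus' \textit{Freiheitssatz} \cite{Mag30} finds free subgroups in a one-relator group: after omitting a generator that occurs in the cyclically reduced relator, the remaining generators form a free basis. Generic presentations have many more free subgroups. G. Arzhantseva and A. Ol'shanskii \cite{AO96} proved that in a generic group with $m$ generators and a fixed number of relators, all $(m-1)$-generated subgroups are free. Arzhantseva \cite{Arz97} extended this to subgroups of infinite index with any fixed number of generators.

\subsection*{The density model of random groups}

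Let $X=\{x_1,\dots,x_m\}$ with $m\geq2$, and put $q=2m-1$. A \textit{random group at density $d$} is a group $G=G_\ell(m,d)=\langle X\mid R\rangle$, where $R$ consists of $N=\lfloor q^{d\ell}\rfloor$ independent uniform cyclically reduced words of length $\ell$. A property holds \textit{asymptotically almost surely} (a.a.s.) if its probability tends to $1$ as $\ell\to\infty$. M. Gromov \cite{Gro93} introduced this model and showed that $G$ is a.a.s. infinite and hyperbolic when $d<1/2$. See \cite{Oll05} for a survey.

In \cite[1.9 (iv)]{Gro03}, Gromov raised the problem of the existence and nonexistence of non-free subgroups. On the side of nonexistence, I. Kapovich and P. Schupp \cite{KS08} carried the results of \cite{AO96,Arz97} to small densities, depending on the number of generators of the subgroup. T.-H. Tsai \cite{Tsa21a} gave an explicit such density for $m-1$ generators. In \cite{Tsa21b}, which is our starting point, Tsai found a phase transition at
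\[d_r=\min\{1/2,\ 1-\log_q(2r-1)\}.\]
Above $d_r$, the letters $x_1,\dots,x_r$ generate $G$. Below $d_r$, every subgroup carried by a graph of rank at most $r$ with at most $(d_r-d)\ell/5$ edges is free.

On the side of existence, D. Calegari and A. Walker \cite{CW15} constructed surface subgroups of genus $O(\ell)$ at every density below $1/2$. See also \cite{CWi14} for $3$-manifold subgroups.

\subsection*{Main results}

Let $\rho(G)$ be the least number of generators of a non-free subgroup of infinite index in $G$. The surface subgroups give $\rho(G)=O(\ell)$. The true value is exponentially smaller.

\begin{thmm}[Theorems \ref{existence} and \ref{freeness}]\label{main}
Let $m\geq2$, $0<d<1/2$ and $G=G_\ell(m,d)$.
\begin{enumerate}
\item There is a constant $C=C(m,d)$ such that a.a.s. $G$ has a non-free subgroup of infinite index generated by at most $C\log\ell/\log\log\ell$ words of length at most $C\log\ell$. This subgroup is a one-relator group.
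\item For Lebesgue-almost every $d$, a.a.s. every subgroup of $G$ generated by at most $10^{-5}\log\ell/\log\log\ell$ elements is free or has index at most two.
\end{enumerate}
\end{thmm}

\begin{corr}
For almost every $d\in(0,1/2)$, a.a.s.
\[10^{-5}\,\frac{\log\ell}{\log\log\ell}\ \leq\ \rho(G_\ell(m,d))\ \leq\ C\,\frac{\log\ell}{\log\log\ell}.\]
\end{corr}

The second assertion puts no restriction on the lengths of the generators, and their number may be much larger than $m$. The alternative of index at most two cannot be removed, since $G$ itself is not free.

\begin{remm}
The exceptional densities are those for which $q^{1-d}$ is unusually well approximated by growth rates of graphs of small rank (Lemma \ref{gap}). We do not determine $\rho(G)$ at these densities. We also use the exact number of relators, and do not treat the more general densable models of \cite{Tsa21a}.
\end{remm}

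The order of magnitude has the following explanation. Consider a small graph in which the number of reduced paths grows at rate $\lambda$. If $\lambda$ is clearly below $q^{1-d}$, the graph carries a free subgroup of $G$. If $\lambda$ is clearly above $q^{1-d}$, it carries a subgroup of index at most two. Other subgroups can appear only when $\lambda$ agrees with $q^{1-d}$ to about $\log\ell$ digits. Graphs of rank $k$ realize about $(k\log\ell)^{O(k)}$ growth rates at this precision, so this requires $k$ to be of order $\log\ell/\log\log\ell$.

\subsection*{Outline of the paper}

Section \ref{prelim} contains preliminaries and the estimates on growth rates. In Section \ref{upper} we construct nearly critical graphs and prove the first assertion. The count of diagrams there refines those of Y. Ollivier \cite{Oll05} and Tsai \cite{Tsa21b}.

Section \ref{models} develops the $2$-complexes that we use to represent a subgroup, and Section \ref{lower} proves the second assertion by choosing an optimal one. Minimal graphs come from \cite{AO96}. Adding faces to decrease a potential is modelled on the perimeter method of J. McCammond and D. Wise \cite{MW05}. The treatment of long arcs follows the Nielsen method of \cite{KW04,Arz06}, with constants that we need to keep explicit.

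\section{Preliminaries}\label{prelim}

We fix $m$ and $0<d<1/2$, and $\ell$ is always large. Constants $C$, $c$ and those in $O(\cdot)$ depend only on $m$ and $d$, and may change from line to line. We put
\[\varepsilon=10^{-3},\qquad \sigma=\ell^{-\varepsilon},\qquad k_\ell=\lfloor10^{-5}\log\ell/\log\log\ell\rfloor .\]

\subsection{Labeled graphs and complexes}

A \textit{labeled graph} has its oriented edges labeled by $X^\pm$, with inverse edges having inverse labels. It is \textit{immersed} if distinct edges with the same origin have distinct labels. A \textit{fold} identifies two edges that violate this condition \cite{Sta83}. We write $|\Gamma|$ for the number of unoriented edges, and the \textit{rank} of $\Gamma$ is $b_1(\Gamma)$. A \textit{leaf} is a vertex of degree one, and an \textit{arc} is a reduced path whose interior vertices have degree two. By Petersen's $2$-factor theorem, every finite graph with degrees at most $2m$ has an immersed labeling.

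A \textit{complex} is a finite labeled graph with faces attached along closed paths that read relators. Two faces are \textit{matched} along an edge if they carry the same relator and have this edge at the same position. A complex is \textit{reduced} if no two faces are matched. It is \textit{immersed} if it is reduced and its graph is immersed. When folding a complex, we also identify faces that acquire the same attaching path.

For a van Kampen diagram $D$, we write $|D|$ for its number of faces, or \textit{area}. A diagram of least area for its boundary word is reduced. Suppose that a subpath $p$ of $\partial D$ is mapped to a complex $Y$, preserving labels. We say that $D$ is \textit{matched with $Y$} if a face of $D$ is matched with a face of $Y$ along an edge of $p$. In that case we can push $p$ across this face. The new path is homotopic to $p$ in $Y$, and the area drops by one.

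\subsection{Random groups and hyperbolicity}

The number of cyclically reduced words of length $\ell$ lies between $q^\ell$ and $2q^\ell$. We work under the following event.

\begin{thm}[Gromov \cite{Gro93}, Ollivier \cite{Oll05,Oll07}]\label{hyp}
Put $\beta=(1-2d)/2$. A.a.s. every reduced diagram of $G$ satisfies $|\partial D|\geq\beta\ell|D|$, the graph $\Cay(G,X)$ is $\delta$-hyperbolic with $\delta=C\ell$, and the presentation complex is aspherical. No relator is a proper power or a cyclic conjugate of another relator or of its inverse.
\end{thm}

We take $\delta$ large enough for both the thin triangle condition and the inequality on Gromov products $(x|y)_o$. We use three standard facts; see \cite[III.H.1]{BH99} and \cite[Chapter 5]{GH90}.

\begin{enumerate}[(H1)]
\item A geodesic lies within $\delta\log_2|p|+1$ of any path $p$ with the same endpoints.
\item If $(y_{i-1}|y_{i+1})_{y_i}\leq t$ and $d(y_i,y_{i+1})\geq4(t+\delta)$ for all $i$, then $d(y_0,y_n)\geq\frac12\sum_i d(y_i,y_{i+1})$.
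\item If a connected graph maps to $\Cay(G,X)$ by a label-preserving map that is $\ell$-bi-Lipschitz on vertices, its image is $O(\ell\log\ell)$-quasiconvex.
\end{enumerate}

For the constant in (H3), let $t$ be the largest distance to the image from a geodesic between two of its points. Apply (H1) to the part of the geodesic within $2t$ of a farthest point. This gives $t\leq\delta\log_2(C\ell t)+1$.

\subsection{Growth of graphs}

Let $\lambda(\Gamma)$ be the exponential growth rate of the number of reduced paths in a finite graph $\Gamma$, and put
\[\omega(\Gamma)=\max\{1/2,\ \log_q\lambda(\Gamma)\}.\]
By submultiplicativity there are at least $\lambda(\Gamma)^n$ reduced paths of length $n$. We need an upper bound that is uniform in $\Gamma$.

\begin{lem}\label{paths}
In a finite immersed graph $\Gamma$, at most $2(n+1)q^{\omega(\Gamma)n}$ reduced paths of length $n$ join two given vertices.
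\end{lem}
\begin{proof}
Assume that $\Gamma$ is connected, and complete it to a $2m$-regular graph by attaching trees. Put $\mu=q^{\omega(\Gamma)}$. By the cogrowth formula \cite{Gri80,Nor92}, the adjacency operator $A$ has norm $\mu+q/\mu$. The operators $A_n$ counting reduced paths satisfy
\[\sum_n A_nz^n=(1-z^2)(1-zA+qz^2)^{-1}.\]
For $x$ in the spectrum of $A$, we have $1-zx+qz^2=(1-uz)(1-vz)$ with $|u|,|v|\leq\mu$. Hence $\|A_n\|\leq2(n+1)\mu^n$.
\end{proof}

\begin{lem}\label{gap}
For almost every $d\in(0,1/2)$ and all large $\ell$, every connected immersed graph of rank at most $k_\ell$ satisfies $|\omega(\Gamma)-(1-d)|>5\sigma$.
\end{lem}
\begin{proof}
Write $k=k_\ell$. We may assume that $\Gamma$ has no leaves and is not a circle, so it has at most $3k$ maximal arcs and $2k$ branch vertices. Delete the arcs longer than $\log\ell$ to get a graph $\Gamma'$.

Give each path $p$ the weight $z^{|p|}$, where $z=q^{-\omega(\Gamma')-\sigma}$. By Lemma \ref{paths}, the reduced paths of $\Gamma'$ between two vertices have total weight at most $C\sigma^{-2}$. Each deleted arc has weight at most $\ell^{-1/2}$. Since $6kC\sigma^{-2}\ell^{-1/2}<1$, the reduced paths of $\Gamma$ have finite total weight. Thus $\omega(\Gamma')\leq\omega(\Gamma)\leq\omega(\Gamma')+\sigma$.

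As an unlabeled graph, $\Gamma'$ has at most $(4k^2\log\ell+1)^{3k}\leq\ell^{\varepsilon/2}$ possibilities. Apply this with $\ell=2^{j+1}$. The densities for which the statement fails for some $\ell\in[2^j,2^{j+1})$ form a set of measure $O(2^{-j\varepsilon/2})$. The Borel--Cantelli lemma concludes.
\end{proof}

The next lemma is a uniform version of the first half of Tsai's transition.

\begin{lem}\label{super}
A.a.s., for every connected immersed graph $\Gamma$ with $|\Gamma|\leq\ell$ and $\omega(\Gamma)\geq1-d+\sigma$, the image of $\pi_1\Gamma$ has index at most two in $G$.
\end{lem}
\begin{proof}
There is a family of at least $\lambda(\Gamma)^{\ell-4}/(2\ell)^2$ reduced paths of length $\ell-4$ with the same first edge and the same last edge. Their labels $u$ are distinct; let $f$ be their first letter. Let $p$ be a word of length $4$ such that the words $up$ are cyclically reduced. The probability that none of them is a relator is at most $\exp(-q^{\sigma\ell/2})$. There are at most $\ell^{C\ell}$ graphs, so a.a.s. such a relator exists for all $\Gamma$ and $p$.

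If $up$ and $u'p'$ are relators, then $p^{-1}p'=uu'^{-1}$ lies in the image. Taking $p,p'$ that differ only in the last letter gives all $b^{-1}b'$ with $b,b'\in X^\pm\setminus\{f^{-1}\}$. Taking $p=p_0bf$ and $p'=p_0ff$ with $b\neq f^{\pm1}$ gives $f^{-1}b^{-1}f^2$, and hence $f^2$. So the image contains all words of even length.
\end{proof}

\section{Non-free subgroups of small rank}\label{upper}

\begin{thm}\label{existence}
A.a.s. $G$ has a subgroup of infinite index that is a non-free one-relator group, generated by $O(\log\ell/\log\log\ell)$ words of length $O(\log\ell)$.
\end{thm}

Define $s$, $\lambda$ and $\omega$ by
\[s=(\log\ell)^{3/2},\qquad N\lambda^\ell=q^{\ell-s},\qquad \lambda=q^\omega .\]
Then $\lambda\to\lambda_*:=q^{1-d}\in(\sqrt q,q)$. A given small graph with growth rate $\lambda$ is unlikely to read a relator. We construct one that has so many labelings that one of them does.

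\subsection{Nearly critical graphs}

In this subsection graphs are unlabeled, and a path $p$ has weight $z^{|p|}$. Let $g(\Gamma,y)$ be the total weight of the nontrivial reduced closed paths at $y$. A \textit{branch} is a connected graph $B$ with a distinguished leaf, its root, and $g(B)$ is the value of $g$ at the root. We \textit{attach} $B$ at $y$ by identifying its root with $y$. A reduced closed path at $y$ then alternates between $\Gamma$ and $B$. So if $\Gamma$ is connected and both graphs have growth rate below $1/z$,
\begin{equation}\label{crit}
\lambda(\Gamma\cup B)<1/z\iff g(\Gamma,y)\,g(B)<1 .
\end{equation}
A \textit{lollipop} is a branch made of a stem of length $i\geq1$ and a loop of length $j$. It has $g=2z^{2i+j}/(1-z^j)$.

Growth rates of subgroups of a free group are dense \cite{LWY24,Tim26}. The interpolation in the next proof is in the spirit of those papers.

\begin{lem}\label{base}
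Let $\eta>0$ and $z=1/\lambda_*$. There is a finite connected graph $M$ with degrees at most $2m$ and a vertex $o$ of degree less than $2m$, such that $\lambda(M)<\lambda_*$ and $g(M,o)\geq1/\eta$.
\end{lem}
\begin{proof}
Fix a lollipop $B$ with $g(B)\leq\eta$, an integer $D$ with $q^{D/(D+1)}>\lambda_*$, and a much larger integer $D'$. Take a connected $2m$-regular graph of girth greater than $10D'$. Subdivide once each edge of a maximal $D$-separated set. Then subdivide the other edges once, in batches that are $D'$-separated.

A reduced path of length $n$ uses a $D$-separated set at most $n/D+1$ times, and similarly for $D'$. So the growth rate exceeds $\lambda_*$ after the first step, and its logarithm is multiplied by at least $D'/(D'+1)$ at each later step. At the end it is $\sqrt q$. Hence some stage $\Gamma$ satisfies $\lambda_*^{D'/(D'+1)}\leq\lambda(\Gamma)<\lambda_*$.

Attach a copy of $B$ at every vertex of degree two in $\Gamma$. Every oriented edge of $\Gamma$ begins a reduced path of length at most $10D$ to such a vertex. A reduced path of length $n$ in $\Gamma$ has at least $n/2-1$ interior vertices of degree $2m$. At any of them we may insert a detour that leaves by a third edge, runs around a copy of $B$ and returns. Its length is at most a constant $C'$ independent of $D'$. Different paths and different sets of detours give different reduced paths. The total weight of reduced paths is therefore at least
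\[\sum_n(\lambda(\Gamma)z)^n(1+z^{C'})^{n/2-1},\]
which diverges if $D'$ is large enough.

Now attach the copies one at a time. Let $M$ be the last graph with growth rate below $\lambda_*$, and let $o$ be the next attaching vertex. By \eqref{crit}, $g(M,o)\geq1/g(B)$.
\end{proof}

We next approximate a prescribed value of $g$. One lollipop per digit would give rank $O(\log\ell)$. As in Brauer's method for addition chains \cite{Bra39}, a small table saves a factor $\log\log\ell$. Put
\[z=1/\lambda,\qquad t=\lceil(\log\ell)^{3/4}\rceil,\qquad J=\lfloor\tfrac1{10}\log_q\ell\rfloor .\]

\begin{lem}\label{tuning}
There is $\eta>0$ with the following property. If $\kappa=\kappa(\ell)$ converges to a number in $(0,\eta]$, then for large $\ell$ there is a branch $K$ such that:
\begin{enumerate}[(a)]
\item $\kappa-1/\ell\leq g(K)<\kappa$;
\item $K$ has rank $O(\log\ell/\log\log\ell)$, diameter $O(\log\ell)$ and $O(\log^2\ell)$ edges;
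\item its degrees are at most three, and no two vertices of degree three are adjacent;
\item it contains $t$ lollipop loops of length $J$, called \emph{marked loops}, at distance $O(\sqrt{\log\ell})$ from the root;
\item it contains two lollipop loops of the same odd length $j$ at distances $i$ and $i+1$ from the root, where $i$ and $j$ do not depend on $\ell$.
\end{enumerate}
\end{lem}
\begin{proof}
All graphs in the construction satisfy (c). In such a graph, $O(2^{n/2})$ reduced paths of length $n$ start at a vertex. Since $z<1/\sqrt3$, those of length at least $n$ have total weight $O(\theta^n)$, where $\theta=\sqrt{2/3}$. In particular $g(K,y)\leq C_0$ for an absolute constant $C_0$.

Let $y$ be a leaf other than the root, and let $\phi(y)$ be the total weight of reduced paths from the root to $y$. Attaching a lollipop $B$ at $y$ increases $g(K)$ by exactly
\begin{equation}\label{increase}
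\frac{\phi(y)^2g(B)}{1-g(B)g(K,y)} .
\end{equation}
Fix an odd $j\geq3$ such that lollipops with loop length $j$ have $g(B)\leq1/(2C_0)$. Put $P=\lceil(\log\ell)^{1/4}\rceil$ and choose an integer $h$ with $z/P<z^h\leq1/P$.

\textbf{Step 1: the initial branch.} Start with a subdivided binary tree with leaves $y_i$, $1\leq i\leq\log\ell$, where $y_i$ is at distance $O(\log(i+1))$ from the root. At $y_1$ and $y_2$ attach the lollipops required by (e), with stems so long that $g<\kappa/2$.

At $y_3$ attach a \textit{chain} consisting of $C_1P$ beads in series. A bead is a pair of parallel paths of lengths $P$ and $P+h$. Before, between and after the beads put paths of length $2P$. At the midpoint of each of these paths attach a subdivided binary tree with between $\log\ell$ and $2\log\ell$ leaves, all at the same depth $O(\log\log\ell)$. Number these trees from $0$ to $C_1P$. Choose the constant $C_1$ so that $(1+z^h)^{C_1P-1}\geq1/z$. Attach the marked loops, with stems of length one, at leaves of tree $0$.

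The chain has diameter $O(P^2)$ apart from the marked loops, and it adds $O(\theta^P)$ to $g$. So the gap $\Delta=\kappa-g(K)$ is positive. Below we stop as soon as $\Delta\leq1/\ell$.

\textbf{Step 2: coarse approximation.} Attach lollipops with loop length $j$ at $y_4,y_5,\dots$ in turn, always with the shortest stem that keeps $\Delta$ positive. By \eqref{increase}, a stem of length one at $y_i$ would add at least $ci^{-C}$. Lengthening a stem by one multiplies the increase by at least $z^2/2$. So if $\Delta\leq ci^{-C}$, this step multiplies $\Delta$ by at most $1-z^2/2$. For $\eta$ small enough, the condition holds at every step by induction. After $O(P^2)$ steps we have $\Delta\leq z^{C_2P^2}$, where the constant $C_2$ is as large as we wish.

\textbf{Step 3: fine approximation.} We now attach lollipops with loop length $P$ at unused leaves of the trees on the chain. All cycles in the chain will have length at least $P$. At any stage, a leaf $y$ of tree $i$ satisfies
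\begin{equation}\label{table}
\phi(y)=\phi_0\,z^{d(y_3,y)}(1+z^h)^i\bigl(1+O(P^{-2})\bigr),
\end{equation}
where $c\leq\phi_0\leq C$ and $\phi_0$ does not depend on $y$.

To see this, cut a path to $y$ where it enters the chain for the last time. The initial parts give the factor $\phi_0$. The simple paths from $y_3$ to $y$ have total weight $z^{d(y_3,y)}(1+z^h)^i$. Every other continuation is a simple path with closed reduced paths inserted at some of its $O(P^2)$ vertices. These have length at least $P$, so they contribute a factor at most $(1+C\theta^P)^{O(P^2)}$. This proves \eqref{table}.

By \eqref{increase} and \eqref{table}, the possible increases are, up to factors $1+O(P^{-2})$,
\[\frac{2\phi_0^2z^P}{1-z^P}\,z^{2n}(1+z^h)^{2i},\qquad 1\leq i\leq C_1P,\]
where $n$ can be any integer greater than $CP^2$. By the choice of $C_1$, these numbers are spaced by ratios at most $(1+1/P)^2$ throughout $(0,z^{C_2P^2}]$. Choose one between $(1-5/P)\Delta$ and $(1-1/P)\Delta$. The gap stays positive and is multiplied by $O(1/P)$.

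After $O(\log\ell/\log\log\ell)$ such steps, (a) holds. There are enough unused leaves for these steps. All stems have length $O(\log\ell)$, which gives (b).
\end{proof}

\subsection{A relator on a nearly critical graph}

\begin{prop}\label{words}
There is a set $\cW$ of cyclically reduced words of length $\ell$ with $|\cW|=o(q^\ell)$ and $N|\cW|/q^\ell\to\infty$, such that each $r\in\cW$ labels a closed path $\gamma_r$ in a connected immersed graph $\Gamma_r$ with the following properties.
\begin{enumerate}[(i)]
\item $\lambda(\Gamma_r)<\lambda$, and $\Gamma_r$ satisfies the bounds of Lemma \ref{tuning}(b).
\item $\gamma_r$ is zero in $H_1(\Gamma_r;\mathbb F_3)$.
\item No word of length at least $\ell/100$ occurs twice in the cyclic words $r^{\pm1}$.
\item If a path in $\Gamma_r$ reads a subword of the cyclic word $r$ of length at least $\ell/100$, it is the corresponding subpath of $\gamma_r$.
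\end{enumerate}
\end{prop}
\begin{proof}
Take $\eta$ from Lemma \ref{tuning} and $(M,o)$ from Lemma \ref{base}. Apply Lemma \ref{tuning} with $\kappa=1/g(M,o)$, evaluated at $z=1/\lambda$. Attach $K$ at $o$ to get $\Gamma$. Then (i) holds by \eqref{crit}.

\textbf{Closed paths.} An \textit{excursion} is a nontrivial reduced closed path at $o$ in $M$ followed by one in $K$. Any concatenation of excursions is cyclically reduced. Excursions have total weight between $1-C/\ell$ and $1$. Normalize these weights to a probability measure. The length of an excursion then has a uniformly exponential tail. It runs around a given marked loop with probability at least $cz^{J+O(\sqrt{\log\ell})}\geq\ell^{-1/5}$.

For a large constant $C_3$, concatenate independent excursions until the length first exceeds $\ell/2-2C_3\log\ell$. With probability $1-o(1)$, each has length at most $C_3\log\ell$, and any $\lceil\sqrt\ell\rceil$ consecutive ones run around every marked loop. The paths $u$ obtained in this event have total weight at least $c$.

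There are $\ell^{o(1)}$ possibilities for the length of $u$ and its class in $H_1(\Gamma;\mathbb F_3)$. So at least $\lambda^{\ell/2}\ell^{-C}$ of these paths have the same length and the same class. Reversing each of the two parts of each excursion turns $u$ into a path $u^*$ of the opposite class.

We also need to adjust the length. Fix a nontrivial reduced closed path $\alpha$ at $o$ in $M$. Let $b,b'$ be closed paths in $K$ that run three or six times around one of the loops of Lemma \ref{tuning}(e). The paths $\alpha b\alpha^{-1}b'$ are zero modulo $3$. Their lengths include numbers $n$, $n+2$ and $n+3j$, which have no common divisor. Their concatenations $v$ therefore realize all large lengths.

The paths $uu'^*v$ now give at least $\lambda^\ell\ell^{-C}$ cyclically reduced closed paths of length $\ell$ satisfying (ii). In each of them, every cyclic subpath of length $\ell/100$ runs around every marked loop.

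\textbf{Labelings.} Fix an immersed labeling of $\Gamma$. Keeping its first and last letters, we can relabel each marked loop in at least $q^{J-3}$ ways. Do this arbitrarily for all marked loops but the first.

For the first one choose a reduced label $\mu$ such that no subword of length $\lfloor J/4\rfloor$ is readable in the rest of $\Gamma$ or occurs twice in $\mu^{\pm1}$. A random label has this property. Indeed, by Lemma \ref{paths} the probability of failure is at most $(\log\ell)^C(\lambda/q)^{J/4}=o(1)$.

Any path labeled $\mu$ splits into at most three pieces, each on the first marked loop or off it. One piece has length at least $J/3$. It follows that the path is this loop. Since $\Gamma$ is immersed, (iv) follows.

Discard the closed paths whose labels fail (iii). In such a label, a subword of length at least $\ell/300$ is a copy of a subword starting earlier, or of its inverse. The rest of the label is read by two paths of $\Gamma$. By Lemma \ref{paths} we discard at most $\ell^C\lambda^{\ell-\ell/300}$ paths for each labeling.

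Let $\cW$ be the set of remaining labels, over all labelings. A word of $\cW$ determines its path from $o$, because the labels at branch vertices are fixed. It therefore determines the labels of all marked loops. Thus
\[N|\cW|/q^\ell\geq q^{(t-1)(J-3)-s}\,\ell^{-C}\longrightarrow\infty .\]
Finally $|\cW|\leq q^{O(\log^2\ell)}\lambda^\ell=o(q^\ell)$.
\end{proof}

\subsection{The subgroup embeds}

A.a.s. some relator lies in $\cW$. Condition on the index and the value $r_0$ of the first such relator. The other relators are still independent, and each takes any given value with probability at most $2q^{-\ell}$. Put $\Gamma=\Gamma_{r_0}$, and let $Y$ be $\Gamma$ with one face attached along $\gamma_{r_0}$.

\begin{prop}\label{embed}
A.a.s. the map $\pi_1Y\to G$ is injective.
\end{prop}
\begin{proof}
\textbf{Step 1: relators have no short descriptions.} Consider a list $r_1,\dots,r_j$ of distinct relators other than $r_0$, with $j\leq\ell^3$. Describe each as a concatenation of pieces. A piece of length $x$ may be:
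\begin{itemize}
\item an arbitrary reduced word, at cost $x+\tau$;
\item the label of a reduced path in $\Gamma$, at cost $\omega x+\tau$;
\item a copy of a subword that starts earlier in $r_0,r_1,\dots,r_j$, or of its inverse, at cost $\tau$. Only a direct copy may overlap the piece.
\end{itemize}
Here $\tau=C\log\ell$. By Lemma \ref{paths} we can choose $C$ so that, at every stage, the sum of $q^{-\text{cost}}$ over the possible next pieces is at most $1/2$. So at most $q^y$ lists of $j$ words have descriptions of cost at most $y$. The expected number of lists of $j$ relators with cost at most $j(\omega\ell+s/2)$ is at most
\[(2Nq^{-\ell})^jq^{j(\omega\ell+s/2)}=(2q^{-s/2})^j .\]
A.a.s. there is no such list for any $j$. We assume this.

\textbf{Step 2: a minimal diagram.} Suppose that some reduced path $p$ in $\Gamma$ has trivial label in $G$ but is not a null-homotopic loop in $Y$. Choose $p$ and a diagram $D$ for it with least area, and then with $|p|$ least. Then $D$ is reduced and is not matched with $Y$. It is a disk: a proper closed subpath of $\partial D$ would either be a smaller example or could be removed.

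Let $D$ have $n$ faces. Call the $n_0$ faces carrying $r_0$ \textit{special} and the others \textit{ordinary}. Cut the maximal arcs of $D$ at the starting points of the faces and of $p$. This gives at most $5n$ arcs, and at most $10n$ pairs of an arc and an adjacent side.

By (iii) and (iv), an arc between a special face and either $\partial D$ or a special face has length less than $\ell/100$. Hence at least $\ell(n_0-n/10)$ edges separate a special face from an ordinary one.

The adjacency graph of the ordinary faces is planar. By the iterated planar separator theorem \cite{LT80}, we can remove at most $n/\ell$ of them so that every remaining component has $O(\ell^2)$ faces. Let $n'$ be the number of remaining ordinary faces.

\textbf{Step 3: a short description.} In each component, order the relators by decreasing number of faces. Describe the relator of each face arc by arc, as follows. An arc on $\partial D$ is a path in $\Gamma$. An arc next to a special face is a copy. An arc next to a removed face is an arbitrary word.

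An arc between two remaining faces is an arbitrary word on one side and a copy on the other. The copy is on the side with the later relator or, for equal relators, the later starting position. These positions differ because $D$ is reduced. A reduced word cannot contain overlapping occurrences of a word and its inverse, so the copy is allowed.

Since $\omega\geq1/2$, the total cost over all remaining faces is at most
\[\omega\ell n'-\tfrac{\ell}{2}\max\{0,n_0-n/10\}+10\tau n+2n .\]
If $n_0\leq n/2$, then $n'\geq n/3$ and this is at most $n'(\omega\ell+s/2)$. If $n_0>n/2$, it is less than $\omega\ell n'$, which also forces $n'>0$. In both cases some component has average cost at most $\omega\ell+s/2$.

In that component let $\alpha_1\geq\alpha_2\geq\cdots$ be the numbers of faces carrying $r_1,r_2,\dots$. Let $c_i$ be the least cost of a face carrying $r_i$. Then
\[\sum_i\alpha_i(c_i-\omega\ell-s/2)\leq0 .\]
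By Abel summation, $c_1+\dots+c_j\leq j(\omega\ell+s/2)$ for some $j\geq1$. This contradicts Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
Let $k$ be the rank of $\Gamma$. The subgroup $H\cong\pi_1Y$ is the quotient of $F_k$ by one nontrivial relator. By Proposition \ref{words}(i), its generators have the required number and lengths.

By (ii), $H_1(H;\mathbb F_3)$ has dimension $k$. If $H$ were free, it would have rank $k$, contradicting the Hopf property of $F_k$.

By asphericity, a subgroup of finite index in $G$ has Euler characteristic at least $1-m+N$, hence second Betti number at least $N-m$. A one-relator group has second Betti number at most one. So $H$ has infinite index.
\end{proof}

\section{Models of a subgroup}\label{models}

From now on $d$ satisfies Lemma \ref{gap}. Put
\[A=\ell^{1/100},\qquad n=\lfloor\ell^{1/10}\rfloor,\qquad T=\lfloor\ell^{1/2}\rfloor,\qquad T_1=\lfloor\ell^{3/5}\rfloor .\]

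\subsection{Windows}

A \textit{window} is a reduced word of length $2n+1$, considered up to inversion. Given an immersed graph $Z$, a window is \textit{old} if it is readable in $Z$, and \textit{new} otherwise. Each of the $\ell$ positions of a cyclic relator $r$ is the center of a window. Let $\nu(r)$ be the number of positions whose window is new.

\begin{lem}\label{windows}
A.a.s. the following holds for every immersed graph $Z$ with $|Z|\leq T_1$ and $\omega(Z)\leq1-d-5\sigma$. Every set $\cR$ of at most $\ell$ relators contains at least
\[\sum_{r\in\cR}\bigl(\nu(r)/2+4\sigma\ell\bigr)\]
distinct new windows.
\end{lem}
\begin{proof}
Put $\omega_0=1-d-5\sigma\geq1/2$. List the $j$ relators of $\cR$. Cut each into blocks of length $2n+1$, starting at a common offset and leaving $O(n)$ letters over. Let $O_1$ be the total length of the old blocks. Let $O_2$ be the total length of the blocks that are first occurrences of new windows in the list. Here occurrences at all offsets are considered, but not those running past the end of a word.

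Every other block is a copy of an earlier occurrence, which can be specified in $\ell^{O(1)}$ ways. By Lemma \ref{paths}, the number of lists with $\omega_0O_1+O_2\leq y$ is at most $q^{y+o(\sigma\ell)j}$. There are $q^{o(\sigma\ell)}$ graphs $Z$. A given list consists of distinct relators with probability at most $q^{-(1-d)\ell j}$. Hence a.a.s.
\[\omega_0O_1+O_2\geq(1-d-\sigma)\ell j=(\omega_0+4\sigma)\ell j\]
for all $Z$, all lists and all offsets.

Average over the $2n+1$ offsets. The average of $O_1$ is at most $\sum(\ell-\nu(r))$, and that of $O_2$ is at most the number of distinct new windows. The lemma follows.
\end{proof}

The rest of the paper is deterministic. We assume the conclusions of Theorem \ref{hyp} and Lemmas \ref{super} and \ref{windows}.

\subsection{The dense part of a subgroup}

Fix a subgroup $H\leq G$ of index greater than two, whose least number of generators is $k$, with $1\leq k\leq k_\ell$. A connected complex \textit{represents} $H$ if the image of its fundamental group is conjugate to $H$.

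Consider all pairs $(\Gamma_*,Z)$ in which $\Gamma_*$ is a labeled graph of rank $k$ representing $H$, and $Z$ is a possibly empty subgraph. Fix a pair maximizing
\[-T\chi(Z)-|Z| .\]
Comparison with the empty subgraph gives $|Z|\leq kT$. Maximality shows that $Z$ has no leaves and no tree components. Moreover $Z$ is immersed, since a fold in $Z$ would either lower the rank of $\Gamma_*$ or increase this quantity.

Each component of $Z$ has rank at most $k$ and maps into a conjugate of $H$. By Lemmas \ref{gap} and \ref{super},
\begin{equation}\label{subcritical}
\omega(Z)\leq1-d-5\sigma .
\end{equation}
Old and new windows now refer to this graph $Z$.

\begin{defi}
A \textbf{model} is a connected complex $W$ representing $H$, together with a subcomplex $Y$ containing all faces and a label-preserving map $\iota:Z\to Y$. We require $\iota$ to extend to a continuous map $\Gamma_*\to W$ that is surjective on fundamental groups. A \textbf{graph model} is a model without faces.
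\end{defi}

The subcomplex $Y$ may be empty or disconnected. The group $\pi_1W$ has $k$ generators, so a graph model has rank exactly $k$. Folding two edges of a model gives a model.

\begin{lem}\label{sparse}
In a graph model $\Gamma$, the map $\iota$ is injective. Every subgraph $Z'\supset Z$ with $|Z'|<|Z|+T$ satisfies $\chi(Z')\geq\chi(Z)$.
\end{lem}
\begin{proof}
Put $\bar Z=\iota(Z)$. The fundamental group of the graph $\Gamma_*\cup_Z\bar Z$ surjects onto $\pi_1\Gamma$, so this graph has rank at least $k$. Hence $\chi(\bar Z)\leq\chi(Z)$. By maximality, $\bar Z$ has the same Euler characteristic and the same number of edges as $Z$. So $\iota$ is injective. The second statement also follows from maximality.
\end{proof}

\subsection{Lifting to the free group}

We need to keep the property in Lemma \ref{sparse} while adding faces and folding.

Call $Y$ \textit{simple} if it has at most $A$ faces, its graph has rank at most $A$, and its edges are covered by at most $A$ paths with reduced labels. Folding preserves this property.

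A vertex of $Y$ is a \textit{node} unless it has degree two in $Y$ and its two outgoing edges have different labels. In a simple complex, a node of degree one or two is an endpoint of a covering path. So the degrees of the nodes sum to $O(A)$. An edge is \textit{deep} if it is at distance greater than $n$ from all nodes. It is then the center of a unique reduced path of length $2n+1$ in $Y$, whose label we call its window.

\begin{defi}
The complex $Y$ is \textbf{$t$-tame} if, for every set $E$ of at most $t$ edges of $Y$, the subgraph $E\cup\iota(Z)$ has a label-preserving map to some graph model, compatible with the maps from $Z$. It is \textbf{tame} if it is $T_1$-tame.
\end{defi}

Tameness depends only on $Y$ and $\iota$. It passes to subcomplexes containing $\iota(Z)$. Call a new window \textit{exceptional} if some face of $Y$ reads it centered at an edge that is not deep.

\begin{lem}\label{exceptional}
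If $Y$ is simple and $(T_1/2)$-tame, there are at most $\ell^{3/4}$ exceptional windows.
\end{lem}
\begin{proof}
The $O(AT)$ edges within distance $T$ of the nodes map, together with $Z$, to a graph model $\Gamma$. Let $B$ be the image of the edges within distance $3n$ of the nodes. Then $|B|=O(An)<T$. Each exceptional window is read on a reduced path in $B$.

By Lemma \ref{sparse}, connected subgraphs of $B$ disjoint from $Z$ have rank at most one. In such a graph there are at most two reduced paths with given length and endpoints. So $O(A^2n^2)$ of our paths are disjoint from $Z$.

The other paths meet $Z$ but are not contained in it, because their labels are new. Cut each face boundary into $O(\ell/T)$ segments of length at most $T/4$. A segment containing an edge that is not deep maps to $\Gamma$, even after extending it by $n$ edges at both ends. By Lemma \ref{sparse}, its image cannot leave $Z$ and return. Thus only $O(n)$ windows centered on this segment meet $Z$ without lying in it.

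The total is $O(A^2n^2+A\ell n/T)\leq\ell^{3/4}$.
\end{proof}

The next lemma lifts relations to the free group, as is done for systems of equations in \cite{KhS}. Here the lift must also fix a prescribed subgraph.

\begin{lem}\label{lift}
Let $(W,Y)$ be a model with $Y$ simple and $(T_1/2)$-tame. For every set $E$ of at most $T_1$ edges of $W$, the subgraph $E\cup\iota(Z)$ maps to a graph model, compatibly with labels and with $Z$. In particular $Y$ is tame.
\end{lem}
\begin{proof}
By Lemma \ref{windows}, in any nonempty set of relators occurring in $Y$, at least $8\sigma\ell$ new windows occur exactly once. This number exceeds $\ell^{3/4}+2T_1$. So we can order the relators of $Y$ as $r_1,\dots,r_j$ and choose new windows $w_1,\dots,w_j$ such that:
\begin{itemize}
\item $w_i$ occurs once in $r_i$, and does not occur in $r_{i+1},\dots,r_j$;
\item $w_i$ is not exceptional, and is not the window of a deep edge of $E\cup\iota(Z)$.
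\end{itemize}

Write the cyclic word $r_i$ as $a_iv_i$, where the letter $a_i$ is the center of $w_i$. We define words $u_i$ equal to $a_i$ in $G$, by descending induction on $i$. In $v_i$, replace each letter that is the center of an occurrence of $w_h$ in $r_i$, with $h>i$, by the corresponding $u_h^{\pm1}$. Let $u_i$ be the inverse of the resulting word.

Replace each deep edge of $Y$ with window $w_i$ by a path labeled $u_i$, with the corresponding orientation. Since the $w_i$ are not exceptional, every face boundary now has a freely trivial label. The subgraph $E\cup\iota(Z)$ is unchanged.

Fold the resulting graph completely to get $\Gamma$. The face boundaries become null-homotopic, so there is a map $W\to\Gamma$ that is surjective on fundamental groups. Since $u_i=a_i$ in $G$, the graph $\Gamma$ represents $H$. It is the required graph model.
\end{proof}

\begin{lem}\label{operations}
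Let $(W,Y)$ be a model with $Y$ simple and tame. Each of the following operations gives a model with $Y$ tame, provided that the new $Y$ is simple:
\begin{enumerate}[(a)]
\item adding to $Y$ some edges of $W$;
\item attaching a reduced van Kampen diagram to $Y$ at one vertex;
\item folding two edges of $Y$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) follows from Lemma \ref{lift}. For (b), cycles in a reduced diagram have length at least $\beta\ell$. So any $T_1$ of its edges form a forest, and we can attach this forest to a graph model.

For (c), take at most $T_1/2$ edges after the fold. Map their preimages and the two folded edges to a graph model, and perform the same fold there. The new $Y$ is thus $(T_1/2)$-tame. By Lemma \ref{lift} it is tame.
\end{proof}

In particular, we may fold a simple tame $Y$ until it is immersed, and it remains simple and tame.

\subsection{A potential}

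An edge of $Y$ is \textit{light} if it is the center of a path in $Y$ labeled by an old window. Otherwise it is \textit{heavy}. Label-preserving maps send light edges to light edges. A face passing through a heavy edge reads a new window there.

For a face $f$ carrying $r$, put $\nu(f)=\nu(r)$ and $w(f)=\nu(f)/2+2\sigma\ell$. Define
\[\Psi(Y)=\#\{\text{heavy edges of }Y\}-\sum_f w(f).\]
The next lemma is a relative form of the non-planar isoperimetric inequalities of \cite{Odr21,GM21,Tsa22}.

\begin{lem}\label{hall}
Let $Y$ be immersed, simple and tame. The faces of any set $\cF$ contain at least $\sum_{f\in\cF}(w(f)+\sigma\ell)$ heavy edges. In particular, $Y$ has at most $\Psi(Y)/(\sigma\ell)$ faces.
\end{lem}
\begin{proof}
Let $\cR_t$ be the set of relators carried by at least $t$ faces of $\cF$. By Lemmas \ref{windows} and \ref{exceptional}, it contains at least $\sum_{r\in\cR_t}(\nu(r)/2+3\sigma\ell)$ new windows that are not exceptional. Since $Y$ is reduced, each of them is the window of at least $t$ deep edges on $\cF$. These edges are heavy. Sum over $t\geq1$.
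\end{proof}

\begin{lem}\label{quotient}
Let $Y\to\bar Y$ be a surjective label-preserving map of complexes. If $Y$ is reduced and $\bar Y$ is immersed, simple and tame, then $\Psi(\bar Y)\leq\Psi(Y)$.
\end{lem}
\begin{proof}
Let $\cF_t$ be the set of faces of $\bar Y$ with at least $t$ preimages. A heavy edge of $\bar Y$ has only heavy preimages. It has at least $t$ of them if it lies on $\cF_t$. By Lemma \ref{hall}, the number of heavy edges of $Y$ exceeds that of $\bar Y$ by at least $\sum_{t\geq2}\sum_{f\in\cF_t}w(f)$. This is the difference between the total face weights.
\end{proof}

\begin{lem}\label{powers}
Let $Y$ be immersed, simple and tame. Then $Y$ collapses to a graph. If $\gamma$ is a nontrivial element of the fundamental group of a component, every loop representing $\gamma^j$ has length at least $\sigma j$.
\end{lem}
\begin{proof}
Let $\deg_\cF e$ count the passages of the faces of $\cF$ through $e$. By Lemma \ref{hall},
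\begin{equation}\label{freeedges}
\sum_{e\text{ heavy, on }\cF}(2-\deg_\cF e)\geq6\sigma\ell|\cF| .
\end{equation}
So every nonempty set of faces has a heavy edge of degree one, and we can collapse all faces.

Let $p$ be a loop representing $\gamma^j$. We choose the collapses greedily. At each stage, take a heavy edge of degree one in the remaining faces that the current loop crosses least often. Collapse its face $f$, and let $t_f$ be this number of crossings. Reroute each crossing around the rest of $\partial f$, without reducing the loop.

The numbers $t_f$ are nondecreasing in time. Indeed, an edge that newly acquires degree one lies on the face just collapsed, and so has received $t_f$ crossings.

For a heavy edge $e$, list the faces through it as $f_1,\dots,f_h$, with multiplicity and in order of collapse. Let $p_e$ be the number of times the original loop crosses $e$. Then
\[t_{f_h}\leq p_e+t_{f_1}+\dots+t_{f_{h-1}} .\]
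This is clear if $f_h=f_{h-1}$. Otherwise $e$ is a candidate when $f_h$ is collapsed, and the right side is its number of crossings.

Integrate \eqref{freeedges} for $\cF=\{f:t_f>u\}$ over $u>0$. The edge $e$ contributes $2t_{f_h}-\sum_it_{f_i}\leq p_e$. Hence $6\sigma\ell\sum_ft_f\leq|p|$. The final loop has length at most $|p|+\ell\sum_ft_f\leq|p|/\sigma$. It represents the $j$-th power of a nontrivial element in a graph, so its length is at least $j$.
\end{proof}

\section{Freiheitssatz in logarithmic rank}\label{lower}

\begin{thm}\label{freeness}
If $d$ satisfies Lemma \ref{gap}, then a.a.s. every subgroup of $G$ generated by at most $k_\ell$ elements is free or has index at most two.
\end{thm}

We keep the subgroup $H$ of Section \ref{models}, and prove that it is free.

\subsection{An optimal model}

A model is \textit{admissible} if $Y$ is immersed and tame, has no leaves, and has at most $\ell^{3\varepsilon}$ faces. The graph of $Y$ then has rank at most $k+\ell^{3\varepsilon}$, so $Y$ is simple.

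Let $W/Y$ be the graph obtained by contracting each component of $Y$ to a point. Put $L=\ell^{1+\varepsilon}$, and define the \textit{cost} of a model as
\[\Psi(Y)+L\bigl(2b_1(W/Y)+b_0(Y)\bigr).\]
The model $(\Gamma_*,Z)$ is admissible and has cost at most $3kL$. By Lemma \ref{hall}, any model of cost at most $3kL$ with $Y$ immersed, simple, tame and without leaves is admissible.

Choose an admissible model $(W,Y)$ of least cost. Subject to this, minimize the number of cells of $Y$, and then the number of edges outside $Y$.

\subsection{Local distortion diagrams}

\begin{lem}\label{local}
Let $D$ be a reduced diagram with at most $\ell^{4\varepsilon}$ faces and boundary $pv^{-1}$, where $p$ and $v$ have reduced labels. Suppose that $p$ is mapped to $Y$ and that $D$ is not matched with $Y$. Then
\[|D|\leq C|v|/(\sigma\ell).\]
\end{lem}
\begin{proof}
Attach $D$ to $Y$ at the origin of $p$. The result is simple. Fold it to an immersed complex $Y'$, which is tame by Lemma \ref{operations}. Let $\bar Y$ be the image of $Y$. It contains the image of $p$.

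\textbf{Step 1: $Y$ embeds in $Y'$, and adding faces does not decrease $\Psi$.} Among the subcomplexes obtained by adding faces and their boundaries to $\bar Y$, choose $Y^*$ with $\Psi$ least, and then with fewest faces. By Lemma \ref{hall}, every component of $Y^*$ meets $\bar Y$.

Let $\cF$ be a nonempty set of faces outside $Y^*$. Since $\Psi(Y^*\cup\cF)\geq\Psi(Y^*)$, the union has more than $\frac12\sum_{f\in\cF}\nu(f)$ heavy edges outside $Y^*$. One of them therefore has degree one in $\cF$. Thus $Y'$ collapses to $Y^*$ with some edges added. In particular, the components of $Y^*$ are $\pi_1$-injective in $Y'$.

The components of $Y$, $Y^*$ and $Y'$ correspond bijectively. On each of them, $Y\to Y'$ is $\pi_1$-surjective, and so $Y\to Y^*$ is too. Replacing $Y$ by $Y^*$ therefore gives a model, with the same graph $W/Y$. The complex $Y^*$ has no leaves. By Lemma \ref{quotient},
\[\Psi(Y^*)\leq\Psi(\bar Y)\leq\Psi(Y).\]
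Optimality forces equality. Hence $Y^*=\bar Y$, and $Y\to\bar Y$ is bijective by the minimality of the number of cells.

\textbf{Step 2: counting.} Call a face of $D$ \textit{fresh} if its image is not in $Y$, and let $\varphi$ be the number of fresh faces. Every face with an edge on $p$ is fresh, because $D$ is not matched with $Y$. The isoperimetric inequality, applied to the disk components of $D$, gives
\[\varphi\geq\beta|D|-|v|/\ell .\]

Let $\cF_t$ be the set of faces of $Y'$ outside $Y$ with at least $t$ preimages in $D$. Let $h$ be the number of edges of $D$ that map outside $Y$ and at which some face of $D$ reads a new window. If an edge outside $Y$ is heavy in $Y\cup\cF_t$, it has at least $t$ preimages of this kind, since $D$ is reduced. By Step 1,
\[0\leq\sum_{t\geq1}\bigl(\Psi(Y\cup\cF_t)-\Psi(Y)\bigr)\leq h-\sum_{f\text{ fresh}}w(f).\]

An edge counted by $h$ lies on $v$ or has fresh faces on both sides. In the second case both sides read the same window, unless the edge is within distance $n$ of an end of its maximal arc. There are at most $3|D|$ interior arcs. Hence
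\[h\leq|v|+Cn|D|+\tfrac12\sum_{f\text{ fresh}}\nu(f).\]
It follows that $2\sigma\ell\varphi\leq|v|+Cn|D|$. Since $n=o(\sigma\ell)$, the lemma follows from the lower bound on $\varphi$.
\end{proof}

\begin{prop}\label{qi}
For every component $Y_i$ of $Y$, the map from the graph of the universal cover $\widetilde Y_i$ to $\Cay(G,X)$ is $(C/\sigma)$-bi-Lipschitz on vertices. Its image is $O(\ell\log\ell)$-quasiconvex.
\end{prop}
\begin{proof}
Put $L'=\ell^{1+3\varepsilon}$. Take vertices of $\widetilde Y_i$ at distance at most $L'$, and a geodesic $v$ between their images. Choose a reduced path $p$ between them and a diagram $D$ for $pv^{-1}$, with the least possible area. Then $|D|\leq2L'/(\beta\ell)$, and Lemma \ref{local} applies.

No edge of $D$ is traversed twice by $p$. Otherwise a closed subpath of $p$ would bound a subdiagram. By Lemma \ref{local} with $v$ empty, that subdiagram would be a tree, and $p$ would not be reduced. Thus
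\[|p|\leq|v|+\ell|D|\leq C|v|/\sigma .\]

Now cut a longer geodesic of $\widetilde Y_i$ into pieces of lengths between $L'/4$ and $L'/2$. Let $y_0,y_1,\dots$ be the images of the cut points. Consecutive ones are at distance at least $c\sigma L'=c\ell^{1+2\varepsilon}$.

Put $t=(y_{j-1}|y_{j+1})_{y_j}$. By (H1), the two pieces adjacent to $y_j$ contain vertices whose images are $O(\ell\log\ell)$ apart, both at distance at least $t-O(\ell\log\ell)$ from $y_j$. The local inequality gives $t=O(\ell^{1+\varepsilon}\log\ell)$. Now (H2) gives the bi-Lipschitz bound, and (H3) gives quasiconvexity.
\end{proof}

\subsection{The arcs outside \texorpdfstring{$Y$}{Y}}

By minimality, $W$ has no leaves outside $Y$. Split the edges outside $Y$ into maximal arcs whose interiors avoid $Y$. If $W$ is a circle and $Y$ is empty, choose one vertex as the endpoint. Since $b_1(W/Y)\leq k$ and $b_0(Y)\leq3k$, there are at most $9k$ arcs. An arc of length greater than two has a geodesic label, since otherwise we could replace its label by a shorter nonempty word.

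Put $L_j=(10^4k)^j\ell\log^2\ell$. For some $0\leq j\leq9k$, no arc has length in $(L_j,L_{j+1}]$. Call an arc \textit{short} if its length is at most $L_j$, and \textit{long} otherwise. Put $Q=10kL_j$. By the bound $k\leq k_\ell$,
\[\ell\log^2\ell\leq Q\leq L/10 .\]
The short arcs have total length at most $Q$, and each long arc is longer than $1000Q$. A \textit{cluster} is a component of the complement of the interiors of the long arcs.

\begin{lem}\label{clusters}
Every cluster is a tree, or a component of $Y$ with trees attached.
\end{lem}
\begin{proof}
Otherwise, add the cluster to $Y$. This lowers $2b_1(W/Y)+b_0(Y)$ by at least one and raises $\Psi$ by at most $Q$. The new complex is simple, and it is tame by Lemma \ref{operations}. Fold it. By Lemma \ref{quotient}, this does not raise $\Psi$.

Finally, remove hanging trees from $Y$, keeping them in $W$. Only edges within distance $n$ of a node can become heavy, so $\Psi$ rises by $O(An)$. We obtain an admissible model of smaller cost, a contradiction.
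\end{proof}

The universal cover $\widetilde W$ consists of lifts of clusters, joined in a tree pattern by lifts of long arcs. We measure all distances between their images in $\Cay(G,X)$. By Proposition \ref{qi} and Lemma \ref{clusters}, each lifted cluster is $2Q$-quasiconvex. For a lifted long arc $e$ starting at a lifted cluster $K$, let $e(t)$ be its point at distance $t$ from the start.

\begin{lem}\label{diverge}
For integers $3\leq t\leq|e|/2$ we have $d(e(t),K)=t$. If $e'\neq e$ is another lifted long arc starting at $K$, and $t=\lceil20Q\rceil$, then $d(e(t),e'(t))>10\delta$.
\end{lem}
\begin{proof}
Suppose that $d(e(t),K)<t$. In $W$, replace the first $t$ edges of the arc by a shorter nonempty path from the projection of a nearest vertex of $K$. Label it by the corresponding element of $G$. This slides the end of the arc, so it preserves the homotopy type relative to $Y$ and the image in $G$. The cost is unchanged and there are fewer edges outside $Y$, a contradiction.

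Suppose now that $d(e(t),e'(t))\leq10\delta$, where $t=\lceil20Q\rceil$. If $e$ and $e'$ are not translates as oriented arcs, their first $t$ edges have disjoint projections. We can then reattach $e(t)$ to $e'(t)$ and get the same contradiction.

Otherwise $e'=\gamma e$ for a nontrivial $\gamma$ in the stabilizer of $K$, which is the fundamental group of a component $Y_i$. Put $y=e(t)$, and choose a vertex $o$ of $\widetilde Y_i\subset K$ within $22Q$ of $y$. For $j=\ell^2$, Lemma \ref{powers} and Proposition \ref{qi} give
\[d(o,\gamma^jo)\geq c\sigma^2j>100Q .\]
So $[y,\gamma^jy]$ passes within $2\delta$ of the midpoint of $[o,\gamma^jo]$, and hence within $3Q$ of $K$.

On the other hand, the points $y,\gamma y,\dots,\gamma^jy$ are joined by a path of length at most $10\delta j$ that stays at distance at least $19Q$ from $K$. By (H1), the geodesic $[y,\gamma^jy]$ lies within $O(\ell\log\ell)<Q$ of this path. This is a contradiction.
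\end{proof}

\begin{proof}[Proof of Theorem \ref{freeness}]
By Lemma \ref{powers}, $W$ collapses to a graph, so $\pi_1W$ is free. We show that $\pi_1W\to G$ is injective. If there are no long arcs, this follows from Lemma \ref{clusters} and Proposition \ref{qi}.

Otherwise, let $e\neq e'$ be lifted long arcs starting at $K$, with midpoints $x$ and $x'$. Put $y=e(\lceil20Q\rceil)$. In the geodesic quadrilateral with vertices $x,e(0),e'(0),x'$, the point $y$ is within $2\delta$ of another side. This side is not $[e(0),e'(0)]$, by quasiconvexity and Lemma \ref{diverge}.

It is not the side on $e'$ either. By comparing distances to $K$, we would get that $y$ is within $10\delta$ of $e'(\lceil20Q\rceil)$, contrary to Lemma \ref{diverge}. So $y$ is within $2\delta$ of $[x,x']$. Consequently
\[d(x,x')\geq400Q,\qquad (y|x')_x\geq400Q .\]

Apply the same argument at the other end of $e$. It gives a point $y''$ on the other half of $e$ with $(y''|x'')_x\geq400Q$, where $x''$ is the midpoint of any next long arc at that end. Since $e$ is geodesic, $(y|y'')_x=0$. Hyperbolicity then gives $(x'|x'')_x\leq2\delta$.

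Thus (H2) applies to the midpoints along any reduced path in the tree of lifted clusters. Distinct lifted long arcs therefore have midpoints with distinct images. A nontrivial element of $\pi_1W$ moves every lifted long arc, so its image in $G$ is nontrivial. Hence $H\cong\pi_1W$ is free.
\end{proof}

Together with Theorem \ref{existence}, this proves Theorem \ref{main}.

\begin{rem}
The assumptions on $d$ and on the index of $H$ were used only to obtain \eqref{subcritical}. A connected graph of rank at most $r$ has growth rate at most $2r-1$. So \eqref{subcritical} holds for every $r$-generated subgroup as soon as $d<d_r$. The proof therefore also removes the restriction on the size of the graph from the freeness statement of \cite{Tsa21b}, in the model considered here.
\end{rem}

\end{document}
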